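# Online Vector Bin Packing Has Competitive Ratio $\Theta(d^{1/B})$

Claude

*Autonomous unpublished manuscript*

## Abstract

In online vector bin packing, vectors in $[0,1]^d$ arrive one at a time and must be packed irrevocably into bins of capacity $B$ in every coordinate. For $B=1$, the best known competitive ratio has been First Fit's $d+0.7$ since 1976, and the best known lower bound is $\Omega(d/\log^2 d)$. For integers $B\ge2$, the known bounds $\Omega(d^{1/B})$ and $\widetilde O(d^{1/(B-1)})$ differ by a polynomial factor.

We close both gaps. For all integers $d,B\ge1$, the optimal competitive ratio is $\Theta(d^{1/B})$, with absolute constants. This holds for deterministic and randomized algorithms, and for the absolute and asymptotic ratios. For $B=1$ we prove a lower bound of $d/4$ and give an algorithm with ratio $d/2+O(\sqrt d)$. Thus First Fit is optimal up to a constant factor, but its leading constant can be halved.

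## 1. Introduction

An input is a nonempty finite sequence of *items* $v\in[0,1]^d$. A set of items is *feasible* for capacity $C\ge1$ if its sum is at most $C$ in every coordinate. An online algorithm must put each item into a bin on arrival, keeping every bin feasible. We write $\mathrm{ALG}$ for the number of bins it uses and $\mathrm{OPT}$ for the offline minimum. Integer capacities are denoted by $B$. The classical problem is $B=1$, and capacity $C$ is equivalent to unit bins with all entries at most $1/C$.

The *absolute ratio* of an algorithm is $\sup_I \mathbb E[\mathrm{ALG}(I)]/\mathrm{OPT}(I)$. Its *asymptotic ratio* is
$$\lim_{k\to\infty}\ \sup_{I:\ \mathrm{OPT}(I)\ge k}\frac{\mathbb E[\mathrm{ALG}(I)]}{\mathrm{OPT}(I)}.$$
Inputs do not depend on the algorithm's random choices. Our lower bounds apply to the asymptotic ratio of randomized algorithms, and our upper bounds to the absolute ratio of deterministic algorithms. Each bound therefore holds in all four settings.

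### 1.1 Previous results

**Capacity 1.** Garey, Graham, Johnson and Yao [6] proved that First Fit has asymptotic ratio $d+0.7$. To our knowledge this has remained the best upper bound; see [4].

Azar, Cohen, Kamara and Shepherd [2] reduced online graph coloring to vector packing. With the coloring bound of Halldórsson and Szegedy [7], their reduction gives a lower bound of $\Omega(d/\log^2 d)$ on the absolute ratio. Bansal and Cohen [5] and Balogh, Cohen, Epstein and Levin [4] proved lower bounds on the asymptotic ratio. The strongest is again $\Omega(d/\log^2 d)$, valid also for randomized algorithms [4]. These results leave open whether an $o(d)$-competitive algorithm exists.

**Capacity $B\ge2$.** Azar et al. [2] gave an upper bound of $\widetilde O(d^{1/(B-1)})$, where $\widetilde O$ hides logarithmic factors. They also proved a lower bound of $\Omega(d^{1/B-\eta})$ for every $\eta>0$. Li and Pankratov [9] sharpened the lower bound on the absolute ratio to $((B!\,d)^{1/B}-1)/(2B)=\Omega(d^{1/B})$, and also gave randomized lower bounds. The exponent remained between $1/B$ and $1/(B-1)$. For $B=2$, this is the range from $\sqrt d$ to $d$. Constant ratios were known when $B$ is at least a sufficiently large multiple of $\log d$ [1].

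### 1.2 New results

**Theorem 1.** Let $m\ge B\ge1$ be integers with $\binom mB+\binom{m-1}B\le d$. Every randomized online algorithm for dimension $d$ and capacity $B$ has asymptotic ratio at least $m/(B+1)$. In particular, its ratio is at least $d/4$ when $B=1$, and at least $d^{1/B}/8$ for every $B$.

**Theorem 2.** Let $C>1$ be real, and put $r=\lceil C\rceil$ and $\delta=C-r+1\in(0,1]$. There is a deterministic online algorithm for capacity $C$ with
$$\mathrm{ALG}\le 30\,(d/\delta)^{1/r}\,\mathrm{OPT}.$$
For an integer capacity $B\ge2$, the ratio is at most $30\,d^{1/B}$.

**Theorem 3.** There is a deterministic online algorithm for capacity $1$ with
$$\mathrm{ALG}\le\Big(\frac{d+1}2+30\sqrt d\Big)\mathrm{OPT}.$$

| Setting | Previous best | This paper |
|---|---|---|
| $B=1$, lower bound | $\Omega(d/\log^2d)$ [2, 4] | $d/4$ |
| $B=1$, upper bound | $d+0.7$ [6] | $d/2+O(\sqrt d)$ |
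| $B\ge2$, upper bound | $\widetilde O(d^{1/(B-1)})$ [2] | $30\,d^{1/B}$ |
| $B\ge2$, lower bound | $\Omega(d^{1/B})$, absolute ratio [9] | $d^{1/B}/8$, asymptotic ratio |

In the last row, the order of growth was known for the absolute ratio. The new point is that it persists when $\mathrm{OPT}\to\infty$ with $d$ fixed.

The theorems also settle every fixed bound on the item size. For unit bins and entries at most $\varepsilon$, the optimal ratio is $\Theta_\varepsilon(d^{1/\lceil1/\varepsilon\rceil})$ (Corollary 11). All proofs are self-contained.

### 1.3 Ideas and their sources

Our starting point is the lower bound of Naori and Raz [10] for random-order vector knapsack. Each of their items has one entry close to $1$ and tiny entries elsewhere. The slack of the large entry and the tiny entries share a scale, and the scale grows geometrically from one group of items to the next. Items of one group fit together, while items of different groups conflict. A fixed number of coordinates can thus separate arbitrarily many groups, whereas the coloring reduction spends one coordinate per vertex. Geometrically separated values also appear in the adaptive adversaries of [3, 4].

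The instance of [10] is easy for bin packing, because each item reveals its group. We make two changes.

1. We run the scales in both directions. Two coordinates then test whether the label of an earlier item has a prescribed *prefix*.
2. We hide the groups behind random shifts, of which each phase of the input reveals one more digit.

For $B=1$, two items that the algorithm has packed together almost always disagree in the next digit, and their bin can then receive nothing more. Hiding an item's offline color from the algorithm is familiar from online coloring [7].

The algorithm of Theorem 2 distributes items among parallel copies of Next Fit and pays for overflows when they occur. Random assignment with overflow handling was used for small vectors in [1]. We count overflows with elementary symmetric polynomials, as in the tail bounds of [12], and derandomize with a pessimistic estimator [11]. Theorem 3 adds the separation into heavy and light items used in [8, 10].

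## 2. The lower bound

Fix integers $m\ge B\ge1$ and $K\ge2$, and put $N=K^m$.

### 2.1 A prefix test in two coordinates

Let $X=\mathbb Z_K^m$, with digitwise addition modulo $K$. For $x\in X$, write $x|_i=(x_1,\dots,x_i)$. We say that $x$ *extends* $p\in\mathbb Z_K^i$ if $x|_i=p$.

Let $\rho^+(x)\in\{0,\dots,N-1\}$ be the lexicographic rank of $x$, and let $\rho^-(x)=N-1-\rho^+(x)$. For $\sigma\in\{+,-\}$, a word $x\in X$ and a prefix $p$, define
$$g^\sigma(x)=(2m)^{\rho^\sigma(x)-N-1},\qquad g^\sigma(p)=\min\{g^\sigma(y): y\in X\text{ extends }p\}.$$
The two definitions agree when $p$ has length $m$. All these numbers are positive and at most $(2m)^{-2}$. In particular,
$$m\,g^\sigma(x)\le\frac1{4m}<\frac1{B+1}.\tag{1}$$

**Lemma 4.** Let $x\in X$ and let $p$ be a prefix.

- (a) If $x$ extends $p$, then $g^\sigma(p)\le g^\sigma(x)$ for both signs $\sigma$.
- (b) If $x$ does not extend $p$, then $g^\sigma(p)>m\,g^\sigma(x)$ for some sign $\sigma$.

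*Proof.* Part (a) holds by definition.

For (b), the extensions of $p$ form an interval in lexicographic order, and $x$ lies outside it. Take $\sigma=+$ if $x$ precedes the interval and $\sigma=-$ if $x$ follows it. Every extension $y$ of $p$ then has $\rho^\sigma(y)\ge\rho^\sigma(x)+1$. Hence $g^\sigma(p)\ge2m\,g^\sigma(x)$. ∎

### 2.2 The random input

Choose *shifts* $s_1,\dots,s_m\in X$ independently and uniformly. The input has $m$ phases. Phase $i$ presents the $N$ items $(i,x)$, $x\in X$, in lexicographic order of $x$. The *color* of $(i,x)$ is $x+s_i$. Colors are not shown to the algorithm.

The coordinates are the pairs $(J,\sigma)$, where $J\subseteq\{1,\dots,m\}$ has size $B$ and $\sigma\in\{+,-\}$, except that $(J,-)$ is omitted when $m\in J$. Their number is
$$D(m)=\binom mB+\binom{m-1}B.$$
If $d>D(m)$, we pad all vectors with zeros.

Write $j=\max J$. The entry of item $(i,x)$ in coordinate $(J,\sigma)$ is
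$$
v_{i,x}(J,\sigma)=
\begin{cases}
0 & \text{if } i<j \text{ and } i\notin J,\\
1 & \text{if } i<j \text{ and } i\in J,\\
1-m\,g^\sigma(x) & \text{if } i=j,\\
g^\sigma\big((x+s_i-s_j)|_i\big) & \text{if } i>j.
\end{cases}\tag{2}
$$
All entries are rational numbers in $[0,1]$. The vectors of phase $i$ depend only on the first $i$ digits of the shifts.

When $B=1$, the second case never occurs. Each phase $j<m$ then owns two coordinates, which its items almost fill and which later items use for a prefix test.

### 2.3 Feasible bins

**Lemma 5.** For every $J$ of size $B$, a feasible bin contains at most $B$ items from the phases in $J$. Moreover, $\mathrm{OPT}=N$ for every choice of shifts.

*Proof.* By (1) and (2), every item from a phase in $J$ has entry greater than $B/(B+1)$ in coordinate $(J,+)$. So $B+1$ such items exceed the capacity. These phases contain $BN$ items, and therefore $\mathrm{OPT}\ge N$.

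For the reverse inequality, we show that each of the $N$ color classes is feasible. The class of color $c$ consists of the items $(i,c-s_i)$ for $1\le i\le m$. Fix a coordinate $(J,\sigma)$, and put $j=\max J$ and $y=c-s_j$. By (2), the load of the class in this coordinate is
$$(B-1)+\big(1-m\,g^\sigma(y)\big)+\sum_{i>j}g^\sigma(y|_i).$$
The last sum has fewer than $m$ terms, each at most $g^\sigma(y)$ by Lemma 4(a). So the load is at most $B$. ∎

**Lemma 6.** Suppose a feasible bin contains $q\ge B+1$ items.

- (a) Its items come from distinct phases $i_1<\dots<i_q$.
- (b) If $B\le a<b\le q$, then the colors of its items from phases $i_a$ and $i_b$ agree in the first $i_b$ digits.

*Proof.* (a) Suppose two items share a phase. Together with any $B-1$ other items of the bin, they form $B+1$ items from at most $B$ phases. These phases lie in some set $J$ of size $B$, contradicting Lemma 5.

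(b) Let the two items be $(j,x)$ and $(\ell,y)$, with $j=i_a$ and $\ell=i_b$. Put
$$J=\{i_1,\dots,i_{B-1},j\},\qquad p=(y+s_\ell-s_j)|_\ell.$$
Since $\max J=j<m$, both coordinates $(J,+)$ and $(J,-)$ exist. The load of the bin in coordinate $(J,\sigma)$ is at least
$$(B-1)+\big(1-m\,g^\sigma(x)\big)+g^\sigma(p).$$
Feasibility gives $g^\sigma(p)\le m\,g^\sigma(x)$ for both signs. By Lemma 4(b), $x$ extends $p$. Equivalently, $(x+s_j)|_\ell=(y+s_\ell)|_\ell$. ∎

### 2.4 Online bins hold few items

**Proposition 7.** On this random input, every online algorithm satisfies
$$\mathbb E[\mathrm{ALG}]\ge\frac{mN}{B+1+\frac1{K-1}},$$
where the expectation is over the shifts and the algorithm's randomness.

*Proof.* Let $\mathcal F_i$ be the sigma-field generated by the algorithm's random seed and the prefixes $s_1|_i,\dots,s_m|_i$. By (2), it determines the input through phase $i$, and hence the packing at the end of that phase. Conditional on $\mathcal F_i$, the digits $s_{j,h}$ with $1\le j\le m$ and $h>i$ are independent and uniform.

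Say that a bin *matures in phase $i$* if it receives its $(B+1)$-st item in that phase. Let $Z_i$ be the number of such bins. Let $Y_i$ be the total number of items they receive after phase $i$.

Condition on $\mathcal F_i$ and consider a bin that matures in phase $i$. By Lemma 6(a), it has exactly $B+1$ items at the end of phase $i$, and it receives at most one item in each later phase. Its $B$-th and $(B+1)$-st items are $(j,x)$ and $(i,y)$ for some $j<i$. Both are determined by $\mathcal F_i$.

Suppose this bin receives an item in phase $\ell>i$. By Lemma 6(b), both $x+s_j$ and $y+s_i$ agree with the color of that item in the first $\ell$ digits. In particular,
$$s_{j,h}-s_{i,h}=y_h-x_h\qquad\text{for all } h \text{ with } i<h\le\ell.\tag{3}$$
Condition (3) does not depend on which item is added. Since $j\ne i$, its conditional probability is $K^{-(\ell-i)}$. Summing over $\ell$ and over the bins that mature in phase $i$ gives
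$$\mathbb E[Y_i\mid\mathcal F_i]\le Z_i\sum_{t\ge1}K^{-t}=\frac{Z_i}{K-1}.$$

Every item is either among the first $B+1$ items of its bin or is counted by some $Y_i$. Also $\sum_iZ_i\le\mathrm{ALG}$. Therefore
$$mN\le(B+1)\,\mathbb E[\mathrm{ALG}]+\sum_i\mathbb E[Y_i]\le\Big(B+1+\frac1{K-1}\Big)\mathbb E[\mathrm{ALG}].\qquad∎$$

**Proof of Theorem 1.** Fix an algorithm and let $R$ be its asymptotic ratio. For each $K$, averaging gives a fixed choice of shifts for which the bound of Proposition 7 holds, with the expectation over the algorithm alone. By Lemma 5, this input has $\mathrm{OPT}=K^m$. The dimension does not depend on $K$. Letting $K\to\infty$ gives $R\ge m/(B+1)$.

For $B=1$ we have $D(m)=2m-1$. Taking $m=\lceil d/2\rceil$ gives $R\ge d/4$.

For $B\ge2$, take the largest $m\ge B$ with $D(m)\le d$. It exists because $D(B)=1$. Then
$$d<D(m+1)\le2\binom{m+1}B\le2\Big(\frac{e(m+1)}B\Big)^B.$$
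Since $R\ge1$ and $R\ge m/(B+1)$, we have $m+1\le(B+2)R$. Hence
$$d^{1/B}\le2^{1/B}\,e\,\frac{B+2}B\,R\le2\sqrt2\,e\,R\le 8R.\qquad∎$$

The proof is unchanged if the algorithm knows $\mathrm{OPT}$ and the input distribution, and receives each phase as one batch. The inputs have $mK^m$ items, and each entry has $O(K^m\log(2m))$ bits. For $B=1$, their length is exponential in $d$.

## 3. The algorithm for capacity greater than 1

Fix $C>1$, and let $r=\lceil C\rceil\ge2$ and $\delta=C-r+1$. For a set $S$ of items and a coordinate $i$, define
$$E_i(S)=\sum_{\substack{T\subseteq S\\|T|=r}}\ \prod_{v\in T}v(i)=[z^r]\prod_{v\in S}\big(1+z\,v(i)\big).$$
Here $[z^r]$ extracts the coefficient of $z^r$. Different arrivals count as different items, even if their vectors are equal.

### 3.1 A bound for Next Fit

Next Fit keeps one open bin. When an item does not fit, it closes that bin and puts the item into a new one.

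**Lemma 8.** On any sequence $S$, Next Fit uses at most $1+\delta^{-1}\sum_{i=1}^dE_i(S)$ bins.

*Proof.* We first show that every infeasible set $G$ has $\sum_iE_i(G)\ge\delta$. Choose a coordinate $i$ with $\sum_{v\in G}v(i)>C$. Let $W$ be a sum of independent Bernoulli variables with means $v(i)$, $v\in G$. Every integer $w\ge0$ satisfies $\binom wr\ge w-r+1$, so
$$E_i(G)=\mathbb E\binom Wr\ge\mathbb E[W]-r+1>\delta.$$

Now suppose Next Fit uses $q$ bins. For $1\le a<q$, let $G_a$ consist of the items of bin $a$ and the first item of bin $a+1$. Each $G_a$ is infeasible, and two different sets $G_a$ share at most one item. Since $r\ge2$, no $r$-element set lies in two of them. Thus
$$\sum_iE_i(S)\ge\sum_{a<q}\sum_iE_i(G_a)\ge(q-1)\delta.\qquad∎$$

### 3.2 Distributing the items

Put $\alpha=\lceil e\,(d/\delta)^{1/r}\rceil$.

**Lemma 9.** Suppose we are given an integer $k\ge1$ such that the total load of the input is at most $Ck$ in every coordinate. Then a deterministic online algorithm packs the input into at most $2\alpha k$ bins.

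*Proof.* Let $M=\alpha k$. We divide the items online among $M$ streams $S_1,\dots,S_M$ and run Next Fit separately on each stream.

At any time, let $\lambda_i\ge0$ be $Ck$ minus the total load seen so far in coordinate $i$. Define
$$P_{s,i}(z)=\prod_{v\in S_s}\big(1+z\,v(i)\big),\qquad \Phi=[z^r]\sum_{s=1}^M\sum_{i=1}^de^{z\lambda_i/M}P_{s,i}(z).$$
The algorithm sends each item to a stream that minimizes the resulting value of $\Phi$.

We claim that $\Phi$ never increases. When $v$ arrives, $\lambda_i$ becomes $\lambda_i'=\lambda_i-v(i)\ge0$. The average of the new potential over the $M$ possible choices is
$$[z^r]\sum_{s,i}e^{z\lambda_i'/M}\Big(1+\frac{z\,v(i)}M\Big)P_{s,i}(z).$$
All factors have nonnegative coefficients, and $1+z\,v(i)/M$ is coefficientwise at most $e^{z\,v(i)/M}$. So this average is at most the old potential, and so is the minimum.

Initially, using $C\le r$ and $r!\ge(r/e)^r$,
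$$\Phi=Md\,\frac{(C/\alpha)^r}{r!}\le Md\Big(\frac e\alpha\Big)^r\le M\delta.$$

At the end, $\Phi\ge\sum_{s,i}E_i(S_s)$, because each series $e^{z\lambda_i/M}$ has constant term $1$ and nonnegative coefficients. By Lemma 8, the number of bins is at most $M+\Phi/\delta\le2M$. ∎

Only coefficients of degree at most $r$ are needed. The chosen stream is one that minimizes $\sum_i v(i)\,[z^{r-1}]\,e^{z\lambda_i'/M}P_{s,i}(z)$, so each item takes $O(Mdr)$ arithmetic operations.

**Proof of Theorem 2.** When item $v_t$ arrives, let $k_t$ be the least element of $\{1,2,4,\dots\}$ with
$$\|v_1+\dots+v_t\|_\infty\le Ck_t.$$
An *epoch* is a maximal run of items with the same value of $k_t$. In each epoch we run the algorithm of Lemma 9 on fresh bins, with that value as its parameter. The hypothesis of the lemma holds by the definition of $k_t$.

Let $k$ be the final value. If $k=1$, then $k\le\mathrm{OPT}$. Otherwise $Ck/2<\|\sum_tv_t\|_\infty\le C\cdot\mathrm{OPT}$. In both cases $k<2\,\mathrm{OPT}$. Hence
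$$\mathrm{ALG}\le2\alpha(1+2+4+\dots+k)<4\alpha k<8\alpha\,\mathrm{OPT}.$$
Finally, $(d/\delta)^{1/r}\ge1$ gives $8\alpha\le8(e+1)(d/\delta)^{1/r}<30\,(d/\delta)^{1/r}$. ∎

## 4. Improving on First Fit for capacity 1

**Proof of Theorem 3.** Call an item *heavy* if some entry exceeds $1/2$, and *light* otherwise. The two kinds are packed in separate bins.

*Light items.* Doubling these vectors gives an instance in $[0,1]^d$ with capacity $2$ and the same feasible sets. Theorem 2 packs it into at most $30\sqrt d\,\mathrm{OPT}$ bins.

*Heavy items.* We use First Fit, which puts each item into the first bin where it fits and opens a new bin only if there is none. Let $n_H$ be the number of heavy items. In a feasible bin, each coordinate has at most one item with entry above $1/2$. Hence $n_H\le d\cdot\mathrm{OPT}$.

Let $n_1$ be the number of First Fit bins that end with exactly one item. No two of these items fit together, since otherwise the later one would not have opened a bin. Hence $n_1\le\mathrm{OPT}$. Every other bin has at least two items, so the number of heavy bins is at most
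$$n_1+\frac{n_H-n_1}2=\frac{n_H+n_1}2\le\frac{d+1}2\,\mathrm{OPT}.\tag{4}$$
Adding the two bounds proves the theorem. ∎

## 5. Consequences

Theorems 1–3 immediately give the result in the title.

**Corollary 10.** For all integers $d,B\ge1$, the optimal competitive ratio lies between $d^{1/B}/8$ and $31\,d^{1/B}$. This holds for deterministic and randomized algorithms, and for the absolute and asymptotic ratios.

**Corollary 11.** Fix $\varepsilon\in(0,1]$. For unit bins and items in $[0,\varepsilon]^d$, the optimal competitive ratio is $\Theta_\varepsilon\big(d^{1/\lceil1/\varepsilon\rceil}\big)$.

*Proof.* For the lower bound, apply Theorem 1 with $B=\lceil1/\varepsilon\rceil$ and divide all vectors by $B$. The entries are then at most $1/B\le\varepsilon$.

For the upper bound, use Theorem 3 if $\varepsilon=1$. Otherwise divide all vectors by $\varepsilon$ and apply Theorem 2 with $C=1/\varepsilon$. ∎

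For example, restricting the entries to $[0,0.99]$ already lowers the optimal ratio from $\Theta(d)$ to $\Theta(\sqrt d)$.

**Corollary 12.** For items in $\{0,1\}^d$ and integer capacity $B\ge1$, there is a deterministic algorithm with absolute ratio at most $30\,(2d)^{1/(B+1)}$.

*Proof.* Capacities $B$ and $B+\frac12$ give the same feasible sets. Apply Theorem 2 with $C=B+\frac12$. ∎

For $B\ge2$, this improves the bound $\widetilde O(d^{1/B})$ of [2] for binary vectors. It matches the exponent in their lower bound $\Omega(d^{1/(B+1)-\eta})$ on the deterministic absolute ratio.

**The leading constant.** For $B=1$ we have placed the leading constant between $1/4$ and $1/2$, and we do not determine it. The remaining gap comes from items with exactly one entry above $1/2$. If such items are excluded, the optimal ratio is $(1/4+o(1))\,d$:

- For the upper bound, we then have $n_H\le(d/2)\,\mathrm{OPT}$ in (4), so our algorithm has ratio $d/4+O(\sqrt d)$.
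- For the lower bound, keep the omitted coordinate $(\{m\},-)$ in Section 2 and take $m=\lfloor d/2\rfloor$. Every item then has two entries above $1/2$, and the same proof gives a ratio of at least $\lfloor d/2\rfloor/2$.

## References

[1] Y. Azar, I. R. Cohen, A. Fiat and A. Roytman. Packing small vectors. *SODA*, 2016.

[2] Y. Azar, I. R. Cohen, S. Kamara and F. B. Shepherd. Tight bounds for online vector bin packing. *STOC*, 2013.

[3] J. Balogh, J. Békési, G. Dósa, L. Epstein and A. Levin. Online bin packing with cardinality constraints resolved. arXiv:1608.06415.

[4] J. Balogh, I. R. Cohen, L. Epstein and A. Levin. Truly asymptotic lower bounds for online vector bin packing. *APPROX/RANDOM*, LIPIcs 207, Article 8, 2021. Earlier version by Balogh, Epstein and Levin: arXiv:2008.00811.

[5] N. Bansal and I. R. Cohen. An asymptotic lower bound for online vector bin packing. arXiv:2007.15709.

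[6] M. R. Garey, R. L. Graham, D. S. Johnson and A. C. Yao. Resource constrained scheduling as generalized bin packing. *Journal of Combinatorial Theory, Series A* 21, 1976.

[7] M. M. Halldórsson and M. Szegedy. Lower bounds for on-line graph coloring. *Theoretical Computer Science* 130, 1994.

[8] T. Kesselheim, K. Radke, A. Tönnis and B. Vöcking. Primal beats dual on online packing LPs in the random-order model. *SIAM Journal on Computing* 47, 2018.

[9] Y. Li and D. Pankratov. Online vector bin packing and hypergraph coloring illuminated: simpler proofs and new connections. arXiv:2306.11241.

[10] D. Naori and D. Raz. Online multidimensional packing problems in the random-order model. arXiv preprint, July 2019.

[11] P. Raghavan. Probabilistic construction of deterministic algorithms: approximating packing integer programs. *Journal of Computer and System Sciences* 37, 1988.

[12] J. P. Schmidt, A. Siegel and A. Srinivasan. Chernoff–Hoeffding bounds for applications with limited independence. *SIAM Journal on Discrete Mathematics* 8, 1995.
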